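\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{Definition}{Definition}[section]
\newtheorem{otherth}{Theorem}
\newtheorem{otherl}[otherth]{Lemma}
\renewcommand{\theotherth}{\Alph{otherth}}
\renewcommand{\theotherl}{\Alph{otherth}}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\C}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\cS}{\mathcal S}
\newcommand{\W}{\mathcal W}
\newcommand{\cD}{\mathcal D}
\newcommand{\db}{\overline{\partial}}
\newcommand{\one}{\mathbf 1}
\numberwithin{equation}{section}

\begin{document}

\title[Projections and atomic decomposition]{Bounded projections and atomic
decomposition for Bergman spaces of arbitrary pseudoconvex domains}
\author{Claude}
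\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that on every pseudoconvex domain in $\C^n$ there is a projection of $L^1$
onto the Bergman space $A^1$ whose norm is bounded in terms of $n$ alone. If the
domain is bounded and $0<p\le 1$, then $A^p$ has an atomic decomposition and is
isomorphic to $\ell^p$. An application to Poincar\'e series for arbitrary discrete
groups is given.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega$ be a domain in $\C^n$, let $dV$ denote Lebesgue measure, and let
$\varphi$ be plurisubharmonic on $\Omega$. For $0<p<\infty$, the Bergman space
$A^p(\Omega,e^{-\varphi})$ consists of the holomorphic functions in
$L^p(\Omega,e^{-\varphi})$, that is, those with
\[
\|f\|^p=\int_\Omega |f|^p\,e^{-\varphi}\,dV<\infty .
\]
When $\varphi=0$ we write $A^p(\Omega)$. The orthogonal Bergman projection is
unbounded on $L^1$ even for the unit disk. There one can replace it by other
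projections \cite{SW}, and Lindenstrauss and Pe\l czy\'nski \cite{LP} showed that
$A^1$ of the disk is isomorphic to $\ell^1$. We study the problem of whether these
facts persist on a general pseudoconvex domain: is $A^1(\Omega)$ complemented in
$L^1(\Omega)$, and is $A^p(\Omega)$ isomorphic to $\ell^p$ for $0<p\le1$?

Positive answers have come from precise knowledge of some reproducing kernel. This
is how projections and atomic decompositions were found for the ball \cite{FR},
for symmetric domains \cite{CR} and for strictly pseudoconvex domains
\cite{Co,Lig}; see also \cite{KT} for $p<1$ on the disk. In the weighted case one
has the kernel estimates of \cite{Chr,Del,Lin}, under regularity assumptions on
$i\partial\db\varphi$. In one variable, uniformization and the work of Bers
\cite{Bers} settle the case $p=1$ on every hyperbolic domain (see also \cite{Fl}).
In several variables there is no such tool, and we have found no result in the
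literature that covers general pseudoconvex domains, even those with smooth boundary.

We answer both questions in every dimension, with no assumption on the boundary. For
every pseudoconvex $\Omega\subset\C^n$ and every plurisubharmonic $\varphi$ there
is a projection of $L^1(\Omega,e^{-\varphi})$ onto $A^1(\Omega,e^{-\varphi})$ of
norm at most $C(n)$ (Theorem \ref{Main}). If $\Omega$ is bounded and $\varphi$ is
bounded below, then for $0<p\le1$ the space $A^p(\Omega,e^{-\varphi})$ has an
atomic decomposition with constants depending only on $n$ and $p$, and is
isomorphic to $\ell^p$ (Theorem \ref{Atomic}).

The construction takes place on a complete K\"ahler--Einstein manifold $M$ of
negative Ricci curvature, and it can be made to commute with any properly
discontinuous group $\Gamma$ of automorphisms. It follows that every integrable
automorphic form of weight $m\ge 2$ is the Poincar\'e series of an integrable
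holomorphic form, with a bound depending only on $n$ and $m$ (Theorem
\ref{Poincare}). For the disk this is classical \cite{Bers}. In higher dimensions,
Earle \cite{Ea} and Koll\'ar \cite[Theorem 7.12]{Ko} proved surjectivity of the
Poincar\'e map under hypotheses on the Bergman kernel. Lu and Zelditch \cite{LZ}
proved it for compact quotients and all sufficiently large weights, leaving open
the size of the least admissible weight. See \cite{ILMM} for recent related work.

Let us explain the difficulty. The twisted $\db$-estimates used in \cite{Del,Lin}
give exponential decay of kernels in the K\"ahler--Einstein distance, but at a rate
that does not improve with $n$, while volumes may grow at a rate of order
$\sqrt n$. So this decay does not give integrability. In addition, neither the
sectional curvature nor the injectivity radius is under control. We apply the
twisted estimate to extremal sections for $L^r$ problems with $r$ close to $0$
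instead, and we apply it repeatedly, each time trading the decay gained for
curvature. The outcome is an integrable majorant for each unit ball, which is an
admissible weight in H\"ormander's theorem (Theorem \ref{Peak}). With it we solve
the $\db$-equation in all degrees, and the lifting property of $\ell^p$ turns these
solutions into a linear projection.

We write $A\lesssim B$ if $A\le CB$, and $A\asymp B$ if also $B\lesssim A$. Unless
we say otherwise, constants depend only on the dimension and on the numerical
parameters in the statement at hand, and never on the manifold.

\section{Preliminaries}

By a \emph{K\"ahler--Einstein manifold} we shall always mean a connected complete
K\"ahler manifold $(M,\omega)$ of complex dimension $n$ with
$\operatorname{Ric}\omega=-\omega$. We denote by $d$ its distance, by $B(x,\varrho)$
its balls and by $\mu$ its volume measure, and we set $v(x)=\mu(B(x,1))$. A
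Hermitian holomorphic line bundle $E$ is said to have \emph{curvature} $a$ if
$-i\partial\db\log|e|^2=a\omega$ for every local holomorphic frame $e$. Thus the
power $K^k$ of the canonical bundle has curvature $k$. The space of holomorphic
sections in $L^p(M,E)$ is denoted by $A^p(M,E)$. The link with domains is the
following result from \cite{MY}.

\begin{otherth}[Mok--Yau]\label{MokYau}
Every bounded pseudoconvex domain in $\C^n$ carries a complete K\"ahler metric with
$\operatorname{Ric}\omega=-\omega$.
\end{otherth}

Fix a maximal set $\{y_j\}\subset M$ of points at mutual distance at least $1$. The
balls $B_j=B(y_j,1)$ cover $M$, and we put $v_j=v(y_j)$. The Bishop--Gromov
inequality has the following standard consequences. For each fixed $\varrho$, the
balls $B(y_j,\varrho)$ have bounded overlap, and $v(x)\asymp v(y)$ when
$d(x,y)\le\varrho$. For $\varrho\le 1$ one has
$\mu(B(x,\varrho))\gtrsim\varrho^{2n}v(x)$. Finally, there is $H=H(n)\ge1$ such that
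\begin{equation}\label{vol}
\int_M e^{-Hd(x,y)}\,d\mu(y)\lesssim v(x),\qquad
\sum_j e^{-Hd(x,y_j)}\lesssim 1,\qquad x\in M .
\end{equation}

\begin{Definition}
For $t\ge0$, a function $\Phi\ge 0$ belongs to the class $\cS_t$ if $\log\Phi$ is
locally the sum of a smooth function and a plurisubharmonic function
$\not\equiv-\infty$, and $i\partial\db\log\Phi\ge-t\omega$.
\end{Definition}

The class $\cS_t$ is stable under positive linear combinations, finite maxima and
locally uniformly convergent sums. Moreover $\cS_t\cdot\cS_{t'}\subset\cS_{t+t'}$,
and $\Phi^\theta\in\cS_{\theta t}$ if $\Phi\in\cS_t$ and $\theta\ge0$. If $s\neq0$
is a holomorphic section of a bundle of curvature $a\ge0$, then $|s|^2\in\cS_a$.

\begin{otherl}\label{mean}
If $\Phi\in\cS_t$, then
\[
\Phi(y)\le\frac{C(n,t)}{v(y)}\int_{B(y,1)}\Phi\,d\mu,\qquad y\in M .
\]
\end{otherl}

Indeed, $\Delta\Phi\ge-c^2\Phi$ with $c=c(n,t)$, so that $\Phi(y)e^{c\xi}$ is
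subharmonic on $M\times\mathbb R$, and the mean value inequality of Li and Schoen
\cite{LiS} applies.

We use H\"ormander's theorem in the form proved by Demailly
\cite[Th\'eor\`eme 5.1]{Dem} for singular weights on complete K\"ahler manifolds.
It is applied to $(n,q)$-forms with values in $E\otimes K^{-1}$.

\begin{otherth}[H\"ormander, Demailly]\label{Horm}
Let $E$ have curvature $a$, let $\Phi\in\cS_t$, and suppose that
$\varepsilon=a-1-t>0$. If $\alpha$ is a $\db$-closed $E$-valued $(0,q)$-form,
$q\ge1$, with $|\alpha|^2\Phi^{-1}$ integrable, then $\alpha=\db u$ with
\[
\int_M|u|^2\,\Phi^{-1}d\mu\le\frac1\varepsilon\int_M|\alpha|^2\,\Phi^{-1}d\mu .
\]
\end{otherth}

Since $\Phi^{-1}$ is locally bounded below, $u$ is locally square integrable. The
following twisted version goes back to Donnelly and Fefferman \cite{DF}. We include
the argument of Berndtsson and Charpentier \cite{BC}, as our weights are not smooth.

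\begin{lemma}\label{twist}
Let $E$, $\Phi$ and $\varepsilon$ be as in Theorem \ref{Horm}, and let
$\psi=b\,d(x,\cdot)$ with $x\in M$ and $|b|\le\sqrt\varepsilon$. Let $f$ be a
compactly supported section of $E$ with $f$ and $\db f$ in $L^2(\Phi^{-1})$. Then
there is $u$ with $\db u=\db f$ and
\[
\int_M|u|^2\,\Phi^{-1}e^{\psi}\,d\mu\le\frac4\varepsilon
\int_M|\db f|^2\,\Phi^{-1}e^{\psi}\,d\mu .
\]
\end{lemma}

\begin{proof}
Let $\psi_N=b\min(d(x,\cdot),N)$, with $N$ so large that $\psi_N=\psi$ on the
support of $f$. Let $u_N$ be the component of $f$ orthogonal to the holomorphic
sections in $L^2(\Phi^{-1}e^{\psi_N/2})$. Then $u_Ne^{\psi_N/2}$ is orthogonal to
the holomorphic sections in $L^2(\Phi^{-1})$. It is therefore the solution of least
norm in that space of
\[
\db w=\big(\db f+\tfrac12u_N\,\db\psi_N\big)e^{\psi_N/2}.
\]
As $|\db\psi_N|\le\sqrt\varepsilon$, Theorem \ref{Horm} gives
$\|u_N\|\le\varepsilon^{-1/2}\|\db f\|+\frac12\|u_N\|$, the norms being those of
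$L^2(\Phi^{-1}e^{\psi_N})$. Hence $\|u_N\|\le2\varepsilon^{-1/2}\|\db f\|$. A
subsequence of $u_N$ converges weakly in $L^2(\Phi^{-1})$ on each ball, and its
limit has the stated properties.
\end{proof}

\section{Estimates for extremal sections and integrable majorants}

The aim of this section is the following result, on which the rest of the paper
depends.

\begin{theorem}\label{Peak}
There are constants $t_*\in(0,1)$ and $C$, depending only on $n$, with the
following property. For every K\"ahler--Einstein manifold $M$ and every $x\in M$
there is $\Phi_x\in\cS_{t_*}$ such that
\[
\Phi_x\ge1\quad\text{on }B(x,1),\qquad\qquad\int_M\Phi_x\,d\mu\le C\,v(x).
\]
\end{theorem}

The inequality $t_*<1$ is what allows us to use $\Phi_x$ in Theorem \ref{Horm} when
$a=2$. We shall build $\Phi_x$ from functions $|s|^r$, where $s$ is a section of
$K^k$ and $r\asymp1/k$. We have no control on how large $k$ must be, so all
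estimates have to be uniform as $r\to0$. Extremal problems of this kind appear in
\cite{NS,Ts,CZ}, and the use of an extremal section in its own weight is taken from
Berndtsson and P\u aun \cite{BP}. The next lemma shows that, for small $r$, the
second variation forces the mass of an extremal section to concentrate.

In the rest of the section $x$ is fixed, $d$ stands for the function $d(x,\cdot)$,
and
\[
\delta(t)=\tfrac15\sqrt{t-1},\qquad t>1 .
\]

\begin{lemma}\label{extremal}
Let $1<t\le\kappa$, let $k\ge4\kappa$ be an integer, and set $r=2\kappa/k$,
$\theta=t/\kappa$, $\delta=\delta(t)$. Given $F\in\cS_\kappa$, define for holomorphic
sections $s$ of $K^k$
\[
I_b(s)=\int_M|s|^r\,F^{\theta-1}e^{bd}\,d\mu .
\]
Suppose that $|b|\le\delta$, that $I_b(s_0)<\infty$ and that $s_0(y)\ne0$ at some
point $y$. Then there is a holomorphic section $s$ with $s(y)=s_0(y)$ and
\[
I_{b+\delta}(s)\,I_{b-\delta}(s)\le4\,I_b(s_0)^2 .
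\]
\end{lemma}

\begin{proof}
The weight $F^{\theta-1}e^{bd}$ is locally bounded below. By normal families and
Fatou's lemma, $I_b$ has a minimizer $s$ among the holomorphic sections that agree
with $s_0$ at $y$. Let $\EE$ denote the integral with respect to the probability
measure $I_b(s)^{-1}|s|^rF^{\theta-1}e^{bd}\,d\mu$, and let $\|\cdot\|$ be the
corresponding $L^2$ norm.

Consider a function $g=h/s$ with $\|g\|<\infty$, where $h$ is a holomorphic section
vanishing at $y$. By minimality, $\EE|1+\tau g|^r\ge1$ for all $\tau\in\C$. The
concavity of $\xi\mapsto\xi^{r/2}$ gives
\begin{equation}\label{concave}
|1+z|^r\le1+r\Re z+\tfrac r2|z|^2,\qquad z\in\C,
\end{equation}
and letting $\tau\to0$ from all directions we find $\EE g=0$. Next, for real $\tau$
the function
\[
\tau^{-2}\big(|1+\tau g|^r+|1-\tau g|^r-2\big)
\]
has nonnegative mean and, by \eqref{concave}, is at most $r|g|^2$. As $\tau\to0$ it
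tends almost everywhere to $r\big((\Im g)^2-(1-r)(\Re g)^2\big)$. By Fatou's lemma
this limit has nonnegative mean. Since $r\le1/2$, we have shown that
\begin{equation}\label{variations}
\EE g=0,\qquad\qquad\|\Re g\|\le\sqrt2\,\|\Im g\| .
\end{equation}

Now let $\chi$ be a real Lipschitz function with compact support. We apply Lemma
\ref{twist} to $f=\chi s$, with
\[
\Phi=|s|^{2-r}F^{1-\theta}\in\cS_{(k-\kappa)+(\kappa-t)}=\cS_{k-t},
\]
so that $\varepsilon=t-1$. We obtain $u$ such that $\chi s-u$ is holomorphic and
$w=u/s$ satisfies $\|w\|\le2(t-1)^{-1/2}\|\nabla\chi\|$. Choose $c\in\C$ so that
$h=\chi s-u-cs$ vanishes at $y$. By the first relation in \eqref{variations},
\[
g=h/s=(\chi-\EE\chi)-(w-\EE w).
\]
Because $\chi$ is real, $\|\Im g\|\le\|w\|$. The second relation then gives
\begin{equation}\label{PI}
\|\chi-\EE\chi\|\le\|\Re g\|+\|w\|\le(1+\sqrt2)\|w\|\le\delta^{-1}\|\nabla\chi\| .
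\end{equation}
Clearly \eqref{PI} remains true if $\chi$ is only constant outside a compact set.

To pass from this Poincar\'e inequality to exponential moments we follow Aida and
Stroock \cite{AS}. Let $d_N=\min(d,N)$ and $Z(\tau)=\EE e^{\tau d_N}$. Taking
$\chi=e^{\tau d_N/2}$ in \eqref{PI} we get
\[
Z(\tau)\le\Big(1-\frac{\tau^2}{4\delta^2}\Big)^{-1}Z(\tau/2)^2,
\qquad|\tau|\le\delta .
\]
Since $Z(2^{-l}\tau)^{2^l}\to e^{\tau\EE d_N}$ as $l\to\infty$, iteration yields
\[
Z(\pm\delta)\le e^{\pm\delta\,\EE d_N}\prod_{l\ge0}\big(1-4^{-l-1}\big)^{-2^l}
\le2\,e^{\pm\delta\,\EE d_N}.
\]
Thus $Z(\delta)Z(-\delta)\le4$. We conclude by letting $N\to\infty$ and using
$I_b(s)\le I_b(s_0)$.
\end{proof}

A single extremal section can only be kept large at one point. To treat a whole
ball we work with many sections at once. Let $\kappa\ge2$ be a constant, which will
be chosen in terms of $n$, and keep the notation $r=2\kappa/k$.

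\begin{Definition}
A pair $(t,b)$, with $0<t\le\kappa$ and $b\in\mathbb R$, is admissible if there is
$C=C(n,\kappa,t,b)$ for which the following holds. Given $M$, $x$, finitely many
points $x_i\in B(x,1)$ and numbers $\nu_i>0$ with $\sum\nu_i=1$, there are, for all
large $k$, holomorphic sections $s_i$ of $K^k$ such that
$F=\sum_i\nu_i|s_i|^r$ satisfies
\begin{equation}\label{adm}
\sum_i\nu_i\log|s_i(x_i)|^r\ge0,\qquad\qquad
\int_MF^{t/\kappa}e^{bd}\,d\mu\le C\,v(x).
\end{equation}
\end{Definition}

How large $k$ must be may depend on all the data, but $C$ may not. Observe that
$|s_i|^r$ and $F$ belong to $\cS_\kappa$, so that $F^{t/\kappa}\in\cS_t$.

\begin{lemma}\label{steps}
The following statements hold.
\begin{enumerate}
\item[(i)] The pair $(\kappa,-H)$ is admissible.
\item[(ii)] If $(t,b)$ is admissible and $0<\rho\le1$, then $(\rho t,b')$ is
admissible for every $b'\le\rho b-(1-\rho)H$.
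\item[(iii)] If $t>1$ and $(t,-\delta(t))$ is admissible, then so is $(t,\delta(t))$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Take a coordinate ball $\{|z|<1\}$ centered at $x_i$, so small that $K$ has a
frame $e$ on it with $|e(x_i)|=1$ and $|e|\le2$. Let $\chi\ge0$ be a cutoff function
in this ball, equal to $1$ near $x_i$. The function $\Phi=\exp(n\chi\log|z|^2)$ is
at most $1$ and lies in some class $\cS_{t'}$. For $k\ge t'+2$, Theorem \ref{Horm}
solves $\db u=e^k\,\db\chi$ with $\int|u|^2\Phi^{-1}d\mu\le C'4^k$. Here $C'$ depends
on $M$ and $x_i$, but not on $k$. The singularity of $\Phi^{-1}$ forces $u(x_i)=0$.
So $s_i=\chi e^k-u$ is holomorphic, $|s_i(x_i)|=1$, and $\int|s_i|^2d\mu\le C''4^k$
with $C''$ independent of $k$. By H\"older's inequality and \eqref{vol},
\[
\int_M|s_i|^re^{-Hd}\,d\mu\le\big(C''4^k\big)^{\kappa/k}
\big(C(n)\,v(x)\big)^{1-\kappa/k}.
\]
The right-hand side tends to $4^\kappa C(n)\,v(x)$ as $k\to\infty$, and (i) follows.

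(ii) We keep the same sections and use \eqref{vol} together with
\[
\int_MF^{\rho t/\kappa}e^{b'd}\,d\mu\le
\Big(\int_MF^{t/\kappa}e^{bd}\,d\mu\Big)^{\rho}
\Big(\int_Me^{-Hd}\,d\mu\Big)^{1-\rho}.
\]

(iii) Put $\theta=t/\kappa$ and $\delta=\delta(t)$. It is enough to prove that if
$(t,b)$ is admissible and $|b|\le\delta$, then $(t,b+\theta\delta)$ is admissible,
since finitely many such steps and (ii) lead from $-\delta$ to $\delta$. Let $s_i$
and $F$ satisfy \eqref{adm}, and define $I_b$ with this $F$. The numbers
$m_i=I_b(s_i)/v(x)$ satisfy
\begin{equation}\label{mi}
\sum_i\nu_im_i=\frac1{v(x)}\int_MF^\theta e^{bd}\,d\mu\lesssim1 .
\end{equation}
Lemma \ref{extremal} provides sections $\tilde s_i$ with $\tilde s_i(x_i)=s_i(x_i)$
and
\[
I_{b+\delta}(\tilde s_i)\,I_{b-\delta}(\tilde s_i)\le4m_i^2\,v(x)^2 .
\]
By \eqref{adm} and Lemma \ref{mean} applied to $F^\theta$, we have $F\lesssim1$ on
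$B(x,2)$. A second application of Lemma \ref{mean}, now to
$|\tilde s_i|^r\in\cS_\kappa$, gives
\[
I_{b-\delta}(\tilde s_i)\gtrsim\int_{B(x_i,1)}|\tilde s_i|^r\,d\mu
\gtrsim v(x)\,|s_i(x_i)|^r .
\]
None of these constants depends on $k$. Let $s_i'$ be the positive multiple of
$\tilde s_i$ for which $I_{b+\delta}(s_i')=v(x)$. The last two inequalities show
that
\[
|s_i'(x_i)|^r\gtrsim m_i^{-2}\,|s_i(x_i)|^{2r}.
\]
From \eqref{adm}, \eqref{mi} and Jensen's inequality we deduce
$\sum\nu_i\log|s_i'(x_i)|^r\ge-C$. On the other hand, $F'=\sum\nu_i|s_i'|^r$
satisfies
\[
\int_M(F')^\theta e^{(b+\theta\delta)d}d\mu\le
\Big(\int_MF'F^{\theta-1}e^{(b+\delta)d}d\mu\Big)^{\theta}
\Big(\int_MF^\theta e^{bd}d\mu\Big)^{1-\theta}\lesssim v(x),
\]
because the first integral on the right equals $v(x)$. Hence the sections
$e^{C/r}s_i'$ satisfy \eqref{adm} for the pair $(t,b+\theta\delta)$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{Peak}}]
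Choose $\eta=\eta(n)\in(0,1/4)$ so small that
\[
b_*=(1-2\eta)\,\tfrac15\sqrt\eta-2\eta H>0 ,
\]
and set
\[
t_*=(1-2\eta)(1+\eta)<1,\qquad\qquad\kappa=\max\big(1+25H^2,\,H/b_*\big).
\]
We first check that $(t_*,b_*)$ is admissible. Take numbers
$\kappa=t_0>t_1>\dots>t_L=1+\eta$, depending only on $n$, such that
$(1-t_{l+1}/t_l)H\le\delta(1+\eta)$. As $H\le\delta(\kappa)$, parts (i) and (iii) of
Lemma \ref{steps} show that $(t_0,\delta(t_0))$ is admissible. If
$(t_l,\delta(t_l))$ is admissible, then so is $(t_{l+1},-\delta(t_{l+1}))$ by (ii),
and therefore $(t_{l+1},\delta(t_{l+1}))$ by (iii). We arrive at the pair
$(1+\eta,\frac15\sqrt\eta)$, and (ii) with $\rho=1-2\eta$ gives $(t_*,b_*)$.

Next we claim that, given $x_i$ and $\nu_i$, there is $\Phi\in\cS_{t_*}$ with
\begin{equation}\label{average}
\int_M\Phi\,d\mu\le C_0\,v(x),\qquad\qquad\sum_i\nu_i\Phi(x_i)\ge2,
\end{equation}
where $C_0=C_0(n)$. Let $s_i$ and $F$ satisfy \eqref{adm} for $(t_*,b_*)$, and let
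$\theta=t_*/\kappa$, so that $\theta H\le b_*$. Define
\[
a_{ij}=\sup_{B_j}|s_i|^r,\qquad a_j=\sum_i\nu_ia_{ij},\qquad
\lambda_i=\sum_je^{-Hd(y_j)}\,\frac{a_{ij}}{a_j}.
\]
By \eqref{vol} we have $\sum\nu_i\lambda_i\lesssim1$. Lemma \ref{mean}, applied to
each $|s_i|^r$, gives $a_j\lesssim\sup_{B(y_j,2)}F$. Applied to $F^\theta$, it then
gives
\[
a_j^\theta\,v_j\lesssim\int_{B(y_j,3)}F^\theta\,d\mu .
\]
The function $\Phi=\max_i\big(|s_i|^r/\lambda_i\big)^\theta$ belongs to $\cS_{t_*}$,
and on $B_j$ it is at most $a_j^\theta e^{\theta Hd(y_j)}$. Therefore
\[
\int_M\Phi\,d\mu\le\sum_ja_j^\theta\,v_j\,e^{\theta Hd(y_j)}
\lesssim\int_MF^\theta e^{b_*d}\,d\mu\lesssim v(x).
\]
Also, by Jensen's inequality and \eqref{adm},
\[
\log\sum_i\nu_i\Phi(x_i)\ge\theta\sum_i\nu_i\log\frac{|s_i(x_i)|^r}{\lambda_i}
\ge-\theta\log\sum_i\nu_i\lambda_i\ge-C .
\]
A constant multiple of $\Phi$ satisfies \eqref{average}. Of course, the claim
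extends to weights $\nu_i\ge0$.

Finally, let $x_1,x_2,\dots$ be dense in $B(x,1)$, and let $\mathcal C$ be the convex
set of those $\Phi\in\cS_{t_*}$ whose integral is at most $C_0v(x)$. For each $N$
there is $\Phi_N\in\mathcal C$ with $\Phi_N(x_i)>1$ for $i\le N$. Otherwise the
convex set $\{(\Phi(x_i))_{i\le N}:\Phi\in\mathcal C\}$ could be separated from
$(1,\infty)^N$, and this would produce a probability vector $\nu$ with
$\sum\nu_i\Phi(x_i)\le1$ for all $\Phi\in\mathcal C$, contrary to \eqref{average}.
The functions $\log\Phi_N$ are locally uniformly bounded above by Lemma \ref{mean},
and they are positive at $x_1$. By the compactness theorem for plurisubharmonic
functions, a subsequence converges in $L^1_{\rm loc}$ and almost everywhere to some
$\log\Phi_x$ with $\Phi_x\in\cS_{t_*}$, and along it $\limsup\Phi_N\le\Phi_x$ at
every point. Thus $\Phi_x(x_i)\ge1$ for all $i$, and $\Phi_x\ge1$ on $B(x,1)$ by
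upper semicontinuity. Fatou's lemma gives the bound for the integral.
\end{proof}

\section{Bounded projections on K\"ahler--Einstein manifolds}\label{secproj}

We can now state the general form of our result.

\begin{theorem}\label{General}
Let $M$ be a K\"ahler--Einstein manifold, let $0<p\le1$, and let $E$ have curvature
$a\ge2/p$. There is $C=C(n,a,p)$ such that the following statements hold.
\begin{enumerate}
\item[(i)] There are linear operators $J:A^p(M,E)\to\ell^p$ and
$S:\ell^p\to A^p(M,E)$ of norm at most $C$ such that $SJ$ is the identity.
\item[(ii)] If $p=1$, there is a projection of $L^1(M,E)$ onto $A^1(M,E)$ of norm
at most $C$.
\end{enumerate}
\end{theorem}

The proof occupies the rest of the section. Partition $M$ into Borel sets
$Q_j\subset B_j$, and let $\W_q$ be the space of $E$-valued $(0,q)$-forms $u$ with
\[
\|u\|_{\W}^p=\sum_jv_j^{1-p/2}\Big(\int_{Q_j}|u|^2\,d\mu\Big)^{p/2}<\infty .
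\]
This space is complete, it embeds continuously in $L^2_{\rm loc}$, and
$\|\cdot\|_\W^p$ is subadditive. H\"older's inequality gives
$\|u\|_{L^p}\le\|u\|_\W$, while for holomorphic sections Lemma \ref{mean} gives
$\|f\|_\W\lesssim\|f\|_{L^p}$. Hence $A^p(M,E)$ is the kernel of $\db$ in $\W_0$,
with an equivalent quasi-norm.

\subsection{The $\db$-equation}

\begin{proposition}\label{dbar}
If $q\ge1$ and $\alpha\in\W_q$ is $\db$-closed, there is $u\in\W_{q-1}$ with
$\db u=\alpha$ and $\|u\|_\W\lesssim\|\alpha\|_\W$.
\end{proposition}

\begin{proof}
We may assume $\|\alpha\|_\W=1$. With the functions of Theorem \ref{Peak}, set
\[
c_j=\Big(\frac1{v_j}\int_{Q_j}|\alpha|^2\,d\mu\Big)^{p/2},\qquad\qquad
\Phi=\sum_jc_j\,\Phi_{y_j}.
\]
Since $\sum c_jv_j=1$, the series converges in $L^1$, and so locally uniformly by
Lemma \ref{mean}. Thus $\Phi\in\cS_{t_*}$, and the same lemma gives
\[
\sum_jv_j\sup_{B_j}\Phi\lesssim\int_M\Phi\,d\mu\lesssim1 .
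\]
As $\Phi\ge c_j$ on $Q_j$, we have $\int|\alpha|^2\Phi^{1-2/p}d\mu\le\sum c_jv_j=1$.
Theorem \ref{Horm} applies to the function $\Phi^{2/p-1}$, because
\[
a-1-\Big(\frac2p-1\Big)t_*\ge\Big(\frac2p-1\Big)(1-t_*)\ge1-t_* .
\]
It gives a solution with $\int|u|^2\Phi^{1-2/p}d\mu\lesssim1$. By H\"older's
inequality,
\[
\|u\|_\W^p\le\sum_j\Big(v_j\sup_{B_j}\Phi\Big)^{1-p/2}
\Big(\int_{Q_j}|u|^2\Phi^{1-2/p}\,d\mu\Big)^{p/2}\lesssim1 .\qedhere
\]
\end{proof}

The weight in this proof depends on $\alpha$, so the solution is not linear in
$\alpha$. We correct this with a smoothing operator.

\subsection{A smoothing operator}

We use the method of finite propagation speed of \cite{CGT}. Let $\cD=\db+\db^{\,*}$
act on $E$-valued $(0,q)$-forms of all degrees, and let $\Box=\cD^2$. Since $M$ is
complete, $\cD$ is essentially self-adjoint, and $e^{i\tau\cD}$ enlarges supports by
a distance at most $|\tau|$ (see \cite{Che}). Fix a real even function
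$\zeta\in C_c^\infty(-1,1)$ with integral $1$, and define
\[
R=\int\zeta(\tau)\,e^{i\tau\cD}\,d\tau .
\]
This operator is a rapidly decreasing real function of $\Box$. So it is
self-adjoint, it preserves degrees and it commutes with $\db$. Both $R$ and $\db R$
are bounded on $L^2$ and enlarge supports by at most $1$. Consequently they act
continuously on $L^2_{\rm loc}$, they are bounded on the spaces $\W_q$, and
$\db Ru=R\,\db u$ whenever $u$ and $\db u$ are in $L^2_{\rm loc}$.

\begin{lemma}\label{smooth}
Let $N$ be the least integer with $N\ge2/p$.
\begin{enumerate}
\item[(i)] $Rf=f$ for every holomorphic section $f$ of $E$.
\item[(ii)] $R$ extends to a continuous map from $L^1_{\rm loc}$ to $L^2_{\rm loc}$.
If $p=1$, then $\|Ru\|_\W\lesssim\|u\|_{L^1}$.
\item[(iii)] On each $\W_q$ one has $R^N=LJ$, where $J:\W_q\to\ell^p$ and
$L:\ell^p\to\W_q$ are linear operators of norm $\lesssim1$.
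\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $u=\chi f$, where the cutoff function $\chi$ equals $1$ on $B(y,3)$. Then
$\cD u=0$ on that ball. For $|\tau|\le1$, the form
$e^{i\tau\cD}u-u=i\int_0^\tau e^{i\xi\cD}\cD u\,d\xi$ therefore vanishes on $B(y,1)$,
and there we have $Rf=Ru=f$.

(ii) The Lichnerowicz formula reads $2\Box=\nabla^*\nabla+\mathcal R$, where
$\mathcal R$ involves only the Ricci curvature of $M$ and the curvature of $E$ (see
\cite[Chapter 1]{MM}). Thus $|\mathcal R|\le c=c(n,a)$. By Kato's inequality
\cite[Chapter VII]{Gu},
\[
|e^{-2\tau\Box}u|\le e^{c\tau}\,e^{\tau\Delta}|u| .
\]
By the estimate of Li and Yau \cite{LY} and volume comparison, the scalar heat
kernel satisfies
\[
\|h_\tau(\cdot,y)\|_{L^2}^2=h_{2\tau}(y,y)\lesssim\max(1,\tau^{-n})/v(y).
\]
Now write $R=R_1(c+1+2\Box)^{-n}$, where $R_1$ is bounded on $L^2$ and
\[
(c+1+2\Box)^{-n}=\frac1{(n-1)!}\int_0^\infty\tau^{n-1}e^{-(c+1)\tau}
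e^{-2\tau\Box}\,d\tau .
\]
Minkowski's inequality gives
\begin{equation}\label{L1L2}
\|Ru\|_{L^2}\lesssim\int_M|u|\,v^{-1/2}\,d\mu .
\end{equation}
Both assertions follow by applying this to each $\one_{Q_j}u$.

(iii) The dual form of \eqref{L1L2} is $|Ru(y)|^2\lesssim\|u\|_{L^2}^2/v(y)$. Hence,
if $B=B(y_j,N+2)$, the operator $\one_BR$ has Hilbert--Schmidt norm $\lesssim1$.
Since
\[
R^N\one_{Q_j}=(\one_BR)^N\one_{Q_j},
\]
the singular values $\sigma_{jl}$ of this operator have $\ell^{2/N}$ quasi-norm
$\lesssim1$. In particular $\sum_l\sigma_{jl}^p\lesssim1$. Write
\[
R^N(\one_{Q_j}u)=\sum_l\sigma_{jl}\,\langle u,e_{jl}\rangle\,g_{jl},
\]
where $e_{jl}$ and $g_{jl}$ are unit vectors of $L^2$, supported in $Q_j$ and in $B$
respectively. Then $\|v_j^{1/2-1/p}g_{jl}\|_\W\lesssim1$, and we can take
\[
Ju=\big(v_j^{1/p-1/2}\sigma_{jl}\langle u,e_{jl}\rangle\big)_{j,l},\qquad
L\big((c_{jl})\big)=\sum_{j,l}c_{jl}\,v_j^{1/2-1/p}g_{jl}.\qedhere
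\]
\end{proof}

The next statement is the classical lifting property of $\ell^p$, $p\le1$, in our
situation.

\begin{coro}\label{lift}
Let $q\ge1$, and let $U$ be a bounded operator on $\W_q$ with $\db U=0$. There is a
linear operator $T:\W_q\to\W_{q-1}$ with $\db T=UR^N$ and $\|T\|\lesssim\|U\|$.
\end{coro}

\begin{proof}
For each unit vector $\mathbf e_l$ of $\ell^p$, Proposition \ref{dbar} gives $u_l$
with $\db u_l=UL\mathbf e_l$ and $\|u_l\|_\W\lesssim\|U\|$. Set
$Tu=\sum_l(Ju)_l\,u_l$. The series converges, with the required bound, because
$\|\cdot\|_\W^p$ is subadditive.
\end{proof}

\subsection{Construction of the projection}

\begin{proof}[\textbf{Proof of Theorem \ref{General}}]
By descending induction on $q$ we construct operators $U_q$ on $\W_q$, of norm
$\lesssim1$, and integers $N_q$ such that
\begin{equation}\label{induction}
\db U_q=0,\qquad\text{and}\qquad U_qu=R^{N_q}u\quad\text{whenever }\db u=0 .
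\end{equation}
All $(0,n)$-forms are closed, so we start with the identity as $U_n$ and with
$N_n=0$. Given $U_q$ with $q\ge1$, Corollary \ref{lift} provides $T_q$ with
$\db T_q=U_qR^N$. Put $N_{q-1}=N_q+N+1$ and
\begin{equation}\label{Uq}
U_{q-1}=R^{N_{q-1}}-T_q\,\db R .
\end{equation}
If $\db u=0$, then $\db Ru=0$, and so $U_{q-1}u=R^{N_{q-1}}u$. For arbitrary
$u\in\W_{q-1}$, the form $\alpha=R^N\db Ru\in\W_q$ is closed, whence
\[
\db U_{q-1}u=R^{N_q}\alpha-U_q\alpha=0 .
\]
This completes the induction.

For $q=0$, \eqref{induction} and Lemma \ref{smooth}(i) say that $U_0$ is a projection
of $\W_0$ onto $A^p(M,E)$. Every $f\in A^p(M,E)$ satisfies $f=U_0R^Nf=U_0LJf$, which
proves (i) with $S=U_0L$. When $p=1$, Lemma \ref{smooth} shows that $P=U_0R$ is the
projection required in (ii).
\end{proof}

\section{Bergman spaces of pseudoconvex domains}

We return to the questions raised in the introduction.

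\begin{theorem}\label{Atomic}
Let $\Omega\subset\C^n$ be a bounded pseudoconvex domain, let $\varphi$ be
plurisubharmonic and bounded below on $\Omega$, and let $0<p\le1$. There are
functions $f_l$ in the unit ball of $A^p(\Omega,e^{-\varphi})$ and linear
functionals $c_l$ such that every $f\in A^p(\Omega,e^{-\varphi})$ satisfies
\[
f=\sum_lc_l(f)\,f_l,\qquad\qquad
\|f\|^p\le\sum_l|c_l(f)|^p\le C(n,p)\,\|f\|^p .
\]
Moreover, $A^p(\Omega,e^{-\varphi})$ is isomorphic to $\ell^p$.
\end{theorem}

\begin{proof}
The Hartogs domain
\[
M=\big\{(z,w)\in\Omega\times\C:\ |w|^2<e^{-\varphi(z)}\big\}
\]
is bounded and pseudoconvex. Give it the metric of Theorem \ref{MokYau} and write
$d\mu=G\,dV$. The Einstein condition means that $i\partial\db\log G=\omega$. So the
trivial line bundle $E$ with the norm $|g|_E=|g|\,G^{-1/p}$ has curvature $2/p$, and
$L^p(M,E)$ is the ordinary space $L^p(M,dV)$.

For a function $f$ on $\Omega$, put $\iota f(z,w)=f(z)$. For a holomorphic function
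$g$ on $M$, put $\varpi g(z)=g(z,0)$. Fubini's theorem and the subharmonicity of
$|g(z,\cdot)|^p$ give
\begin{equation}\label{hartogs}
\|\iota f\|_{L^p(M)}^p=\pi\|f\|^p,\qquad\qquad
\pi\|\varpi g\|^p\le\|g\|^p_{L^p(M)} .
\end{equation}
With $J$ and $S$ from Theorem \ref{General}, the identity of
$A^p(\Omega,e^{-\varphi})$ factors through $\ell^p$ as $(\varpi S)(J\iota)$. Up to a
normalizing constant, we take for $f_l$ the images under $\varpi S$ of the unit
vectors, and for $c_l$ the coordinates of $J\iota$.

The factorization also shows that $A^p(\Omega,e^{-\varphi})$ is isomorphic to a
complemented subspace of $\ell^p$. It has infinite dimension, as it contains the
polynomials. Every such subspace is isomorphic to $\ell^p$, by the theorems of
Pe\l czy\'nski \cite{Pe} for $p=1$ and Stiles \cite{St} for $p<1$.
\end{proof}

For $p=1$, the uniformity of the constants lets us drop both boundedness
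assumptions.

\begin{theorem}\label{Main}
Let $\Omega\subset\C^n$ be any pseudoconvex domain, and let
$\varphi\not\equiv-\infty$ be plurisubharmonic on $\Omega$. There is a linear
projection of $L^1(\Omega,e^{-\varphi})$ onto $A^1(\Omega,e^{-\varphi})$ whose norm
is bounded by a constant depending only on $n$.
\end{theorem}

\begin{proof}
Under the assumptions of Theorem \ref{Atomic}, let $P$ be the projection given by
Theorem \ref{General}(ii) on the Hartogs domain. By \eqref{hartogs}, the operator
$\varpi P\iota$ has the desired properties.

In general, let $\Omega_j$ be bounded pseudoconvex domains increasing to $\Omega$,
let $\varphi_j=\max(\varphi,-j)$, and let $P_j$ be the corresponding projections. The
weights $e^{-\varphi_j}$ increase to $e^{-\varphi}$. So for
$f\in L^1(\Omega,e^{-\varphi})$ and $j\ge l$,
\[
\int_{\Omega_l}|P_jf|\,e^{-\varphi_l}\,dV\le C(n)\,\|f\| .
\]
Thus the functions $P_jf$ form a normal family. Let $P_\infty f$ be their locally
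uniform limit along a fixed free ultrafilter. Then $P_\infty$ is linear, and it
fixes the elements of $A^1(\Omega,e^{-\varphi})$. The last inequality passes to the
limit on each compact subset of $\Omega_l$, and monotone convergence gives
$\|P_\infty f\|\le C(n)\|f\|$.
\end{proof}

\begin{coro}
With $\Omega$ and $\varphi$ as in Theorem \ref{Main}, either
$A^1(\Omega,e^{-\varphi})$ has finite dimension, or it is isomorphic to $\ell^1$ and
its dual is isomorphic to $\ell^\infty$.
\end{coro}

\begin{proof}
The unit ball of this separable space is compact for locally uniform convergence,
so the space is a dual \cite{Ng}. By a theorem of Lewis and Stegall \cite{LS}, an
infinite dimensional complemented subspace of $L^1$ that is a separable dual is
isomorphic to $\ell^1$.
\end{proof}

\section{Poincar\'e series}

Let $\Gamma$ be a group of biholomorphisms of a K\"ahler--Einstein manifold $M$,
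acting properly discontinuously. Since the metric is unique \cite{CY}, $\Gamma$ acts
by isometries. We write $\gamma u$ for the induced action on forms with values in
$K^m$. The points with nontrivial stabilizer form a null set, so there is a Borel
set $D$ whose translates partition $M$ up to a null set. Let $A^1_\Gamma(M,K^m)$ be
the space of $\Gamma$-invariant holomorphic sections $g$ of $K^m$ with finite norm
$\int_D|g|\,d\mu$. The Poincar\'e series
\[
\Theta u=\sum_{\gamma\in\Gamma}\gamma u
\]
defines a continuous map from $L^1$ to $L^1_{\rm loc}$, and a contraction from
$A^1(M,K^m)$ to $A^1_\Gamma(M,K^m)$.

\begin{theorem}\label{Poincare}
For every integer $m\ge2$, the map $\Theta:A^1(M,K^m)\to A^1_\Gamma(M,K^m)$ is onto,
and it has a linear right inverse of norm at most $C(n,m)$.
\end{theorem}

\begin{proof}
We take $p=1$ and $E=K^m$ in Section \ref{secproj}. The operators $R$ and $\db$
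commute with $\Gamma$. Each set $\gamma Q_j$ meets a bounded number of the sets
$Q_l$, and $v_l\asymp v_j$ for these. Hence the elements of $\Gamma$ act on $\W_q$
with norm $\lesssim1$.

Suppose that the operator $U$ in Corollary \ref{lift} commutes with $\Gamma$, and
replace $T$ by
\[
\widetilde Tu=\sum_{\gamma\in\Gamma}\gamma\,TR\big(\one_D\,\gamma^{-1}u\big).
\]
Since $\sum_\gamma\|\one_D\gamma^{-1}u\|_{L^1}=\|u\|_{L^1}$, Lemma \ref{smooth}(ii)
gives $\|\widetilde Tu\|_\W\lesssim\|U\|\,\|u\|_{L^1}$. The operator $\widetilde T$
commutes with $\Gamma$, and
\begin{equation}\label{equiv}
\db\widetilde T=UR^{N+1},\qquad\qquad
\Theta\widetilde Tu=\Theta\,TR\big(\one_D\,\Theta u\big).
\end{equation}
We may therefore carry out the induction \eqref{Uq} with $\widetilde T_q$ and $N+1$
in place of $T_q$ and $N$, and all the $U_q$ then commute with $\Gamma$. This gives a
projection of $L^1(M,K^m)$ onto $A^1(M,K^m)$, of norm $\lesssim1$, of the form
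\[
P=R^{N_0+1}-\widetilde T_1\,\db R^2 .
\]

Let $g\in A^1_\Gamma(M,K^m)$ and $u=\one_Dg$, so that $\Theta u=g$. The operators $R$
and $\db R^2$ are continuous on $L^1_{\rm loc}$, and so they commute with $\Theta$.
By Lemma \ref{smooth}(i),
\[
\Theta R^{N_0+1}u=g,\qquad\qquad\Theta\,\db R^2u=\db g=0 .
\]
The second identity in \eqref{equiv} now gives $\Theta\widetilde T_1\db R^2u=0$.
Thus $\Theta Pu=g$, and $g\mapsto P(\one_Dg)$ is the required right inverse.
\end{proof}

The theorem applies to every discrete group of automorphisms of a bounded
pseudoconvex domain. It also applies to every Galois covering of a projective
manifold with ample canonical bundle, since such a manifold is K\"ahler--Einstein by
the theorem of Aubin and Yau. The value $m=1$ has to be excluded, because
$A^1(M,K)=\{0\}$ when $M$ is the disk.

\section{Concluding remarks}

Our method does not reach the range $1<p<2$, where $\ell^p$ no longer has the
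lifting property used in Corollary \ref{lift}. It would be interesting to know
whether $A^p(\Omega)$ is complemented in $L^p(\Omega)$ for these exponents on all
pseudoconvex domains of all dimensions. The projections and atoms obtained here are
not explicit, and we do not know whether they can always be built from the
reproducing kernel of a single weighted Bergman space. Finally, we have made no
attempt to optimize the constants. The best value of $t_*$ in Theorem \ref{Peak},
and the growth with $n$ of the best bound in Theorem \ref{Main}, are not determined
by our proof.

\end{document}
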